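\documentclass[12pt]{amsart}
\usepackage[text={420pt,660pt},centering]{geometry}
\usepackage{esint,amssymb,mathtools}
\newtheorem{proposition}{Proposition}
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{lemma}[proposition]{Lemma}
\numberwithin{equation}{section}
\numberwithin{proposition}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Rd}{\mathbb{R}^d}
\newcommand{\Zd}{\mathbb{Z}^d}
\newcommand{\N}{\mathbb{N}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\X}{\mathcal{X}}
\renewcommand{\O}{\mathcal{O}}
\renewcommand{\a}{\mathbf{a}}
\newcommand{\ahom}{\overline{\mathbf{a}}}
\newcommand{\res}{\mathbf{r}}
\newcommand{\M}{\mathsf{M}}
\newcommand{\LL}{\mathsf{L}}
\newcommand{\kk}{\mathsf{k}}
\newcommand{\ep}{\varepsilon}
\newcommand{\cu}{\square}
\newcommand{\uL}{\underline{L}^2}
\newcommand{\data}{\mathrm{data}}

\begin{document}

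\title[Nonlinear homogenization in high contrast]{Homogenization and large-scale regularity for nonlinear elliptic equations in high contrast}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study monotone elliptic equations and systems in divergence form, with random coefficients having a unit range of dependence and a large ellipticity ratio $\Lambda$. We prove that homogenization occurs at an algebraic rate, with an exponent independent of $\Lambda$, beyond a length scale which is at most $\exp(C\log^3\Lambda)$. For scalar equations in dimensions $d\geq3$ this length is at most a fixed power of $\Lambda$. In the scalar case we also obtain a large-scale $C^{0,1}$ estimate above the same length, with a constant polynomial in $\Lambda$. The minimal scale has optimal stochastic integrability. Estimates of this kind were previously known only for linear equations. The proof combines Talagrand's concentration inequality with a continuation argument in the contrast.
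\end{abstract}

\maketitle

\section{Introduction}

\subsection{Motivation and informal summary of main results}

How large must a sample of a random nonlinear material be before it behaves like a homogeneous one? We consider this question for
\begin{equation}\label{e.pde}
-\nabla\cdot\a(\nabla u(x),x)=0\quad\mbox{in }U\subseteq\Rd,\qquad d\geq2,
\end{equation}
where $\a$ is uniformly monotone in its first variable and has a unit range of dependence in its second. The main example is $\a=D_pL$, for a Lagrangian satisfying $I\leq D^2_pL\leq\Lambda I$. We are interested in the dependence of the answer on the contrast~$\Lambda$.

For fixed $\Lambda$ the theory is well developed. Dal Maso and Modica~\cite{DM} proved qualitative homogenization. An algebraic rate and a large-scale $C^{0,1}$ estimate were obtained by Armstrong and Smart~\cite{AS}, and extended to monotone operators by Armstrong and Mourrat~\cite{AM}. For smoother nonlinearities, Armstrong, Ferguson and Kuusi~\cite{AFK,AFK2} showed that homogenization commutes with linearization and developed a higher regularity theory, and Fischer and Neukamm~\cite{FN} proved optimal rates under a spectral gap assumption. These works rely on subadditive iterations, or on the estimates of Meyers and De Giorgi--Nash, whose exponents deteriorate at least like a power of $\Lambda^{-1}$. The resulting bounds give no information below a length scale which is exponential in a power of~$\Lambda$.

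For \emph{linear} equations this barrier was broken by Armstrong and Kuusi~\cite{AK}, who bounded the homogenization length by $\exp(C\log^2\Lambda)$; see also~\cite{Lau} for the parabolic case. Armstrong, Kuusi and Loher~\cite{AKL} recently improved the bound to a fixed power of $\Lambda$. These results rest on the renormalization of coarse-grained \emph{matrices}, in a geometry adapted to them. A nonlinear equation has no such matrices, and its effective anisotropy changes with the slope.

In this paper we bound the homogenization length of~\eqref{e.pde} by
\[
\Lambda^{C}\quad\mbox{for scalar equations in $d\geq3$},\qquad
\exp(C\log^3\Lambda)\quad\mbox{for all systems in $d\geq2$}.
\]
Beyond this length the error decays with an exponent independent of $\Lambda$. We assume neither variational structure nor any smoothness of $\a$ beyond Lipschitz continuity in the gradient variable.

The proof has two main ideas. The first is that, by monotonicity, resampling the coefficients in a set changes a solution by at most a power of $\Lambda$ times the energy which the \emph{original} solution has in that set. This is the hypothesis under which Talagrand's inequality~\cite{T} applies. Homogenization then follows as soon as no mesoscopic block carries more than a fraction $\Lambda^{-C}$ of the energy. For scalar equations in $d\geq3$ this holds because solutions are bounded and small blocks have small capacity. The use of bounded massive correctors in $d\geq3$ goes back to Yurinskii~\cite{Y}, and the link between local energy and concentration is central to the work of Gloria and Otto~\cite{GO}.

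The second idea treats $d=2$ and systems. We deform the equation into the Laplace equation in $O(\log\Lambda)$ steps, each changing the energy density by a bounded factor. If one operator of the chain has homogenized, then solutions for the next satisfy a large-scale hole-filling inequality whose constant \emph{does not depend on~$\Lambda$}. This prevents concentration of energy, and the first idea shows that the next operator homogenizes as well. Hole filling is due to Widman~\cite{W}, and the principle that coarse-grained ellipticity can replace the microscopic one is from~\cite{AK}.

We do not obtain a polynomial bound for $d=2$ or for systems. Also, unlike~\cite{AK,AKL}, we assume uniform ellipticity.

\subsection{Statement of the main results}

We fix $d\geq2$ and the number $\kk\geq1$ of components of $u$, and write $\data:=(d,\kk)$. \emph{Throughout the paper, the constants $C$ and $c$ depend only on $\data$}, unless indicated otherwise. Let $\Lambda\geq2$ and $\M_0\geq0$. We consider Carath\'eodory maps $\a:\R^{\kk\times d}\times\Rd\to\R^{\kk\times d}$ such that, for all $p,p'$ and almost every $x$:
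\begin{enumerate}
\item[(A1)] $(\a(p,x)-\a(p',x))\cdot(p-p')\geq\max\bigl\{|p-p'|^2,\ \Lambda^{-1}|\a(p,x)-\a(p',x)|^2\bigr\}$;
\item[(A2)] $|\a(0,x)|\leq\M_0$.
\end{enumerate}
Condition (A1) holds if $\a=D_pL$ with $I\leq D_p^2L\leq\Lambda I$. It also holds for every $\sqrt\Lambda$--Lipschitz map which is strongly monotone with constant one. Let $\F(U)$ be the $\sigma$--algebra generated by the restriction of $\a$ to $x\in U$. The law $\P$ of $\a$ satisfies:
\begin{enumerate}
\item[(P1)] $\F(U)$ and $\F(V)$ are independent if $\operatorname{dist}(U,V)\geq1$;
\item[(P2)] $\P$ is invariant under $\Zd$--translations.
\end{enumerate}
A random operator with these four properties is called \emph{admissible}.

Let $\langle f\rangle$ denote the expected average of a stationary field $f$ over a period cell. We recall the standard definition of the homogenized operator (see~\cite{JKO}). For each $\xi$ there is a unique stationary, square integrable gradient field $F_\xi$ such that $\langle F_\xi\rangle=\xi$ and $\sigma_\xi:=\a(F_\xi,\cdot)$ is divergence-free. One sets $\ahom(\xi):=\langle\sigma_\xi\rangle$, and we have $\langle F_\xi\cdot\sigma_{\xi'}\rangle=\xi\cdot\ahom(\xi')$. It follows that $\ahom$ satisfies (A1) and $|\ahom(0)|\leq2\Lambda\M_0$. If $\a=D_pL$, then $\ahom=D\overline L$ with $\overline L(\xi)=\langle L(F_\xi,\cdot)\rangle$.

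Our results involve the length
\begin{equation}\label{e.L}
\LL:=\begin{cases}\Lambda^{C_*}&\mbox{if $\kk=1$ and $d\geq3$},\\ \exp(C_*\log^3\Lambda)&\mbox{otherwise},\end{cases}
\end{equation}
and an exponent $\alpha>0$. Both $C_*$ and $\alpha$ depend only on $\data$. We write $X\leq\O_d(C)$ to mean $\E[\exp((X_+/C)^d)]\leq2$, and $\|f\|_{\uL(U)}:=(\fint_U|f|^2)^{1/2}$.

\begin{theorem}[Quantitative homogenization in high contrast]\label{t.homog}
For every $\M>0$ with $\M\geq\M_0$ there is a random variable $\X\geq1$ with $\X\leq\O_d(C)$ such that the following holds. Let $U\subseteq B_1$ be a Lipschitz domain and $\delta,\ep\in(0,1]$. If
\begin{equation*}
\left\{\begin{aligned}
&-\nabla\cdot\a\left(\nabla u^\ep,\tfrac x\ep\right)=0=-\nabla\cdot\ahom(\nabla\overline u)\quad\mbox{in }U,\\
&u^\ep-\overline u\in H^1_0(U),\qquad\|\nabla\overline u\|_{L^{2+\delta}(U)}\leq\M,
\end{aligned}\right.
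\end{equation*}
then, for a constant $C(U,\data)<\infty$,
\begin{equation*}
\|u^\ep-\overline u\|_{L^2(U)}+\left\|\a\left(\nabla u^\ep,\tfrac\cdot\ep\right)-\ahom(\nabla\overline u)\right\|_{H^{-1}(U)}\leq C\Lambda^3\M\,(\LL\X\ep)^{\alpha\delta}.
\end{equation*}
\end{theorem}

The tail of $\X$ is that of a volume-order large deviation, which is the best possible (see~\cite[Section 3.6]{AKM}), and it does not depend on $\Lambda$.

Our second result is a large-scale $C^{0,1}$ estimate. The proof in~\cite{AS} borrows $C^{1,\beta}$ regularity from the homogenized equation, which is not available with a useful exponent in high contrast. We use only the local boundedness of subsolutions.

\begin{theorem}[Large-scale $C^{0,1}$ estimate]\label{t.lip}
Suppose that $\kk=1$, and let $\M$ and $\X$ be as in Theorem~\ref{t.homog}. If $\LL\X\leq r\leq R$ and $u$ solves~\eqref{e.pde} in $B_R$ with $\|\nabla u\|_{\uL(B_R)}\leq\M$, then
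\[
\|\nabla u\|_{\uL(B_r)}\leq C\Lambda^{d+1}\M.
\]
\end{theorem}

The last result concerns the computation of effective properties from a finite sample $\cu_N:=(0,N)^d$.

\begin{theorem}[Finite-volume approximation]\label{t.finite}
Let $N\in\N$ and let $v$ solve~\eqref{e.pde} in $\cu_N$ with boundary values $x\mapsto\xi x$. Then
\[
\E\left[\|\nabla v-F_\xi\|^2_{\uL(\cu_N)}\right]\leq(\LL/N)^\alpha(|\xi|+\M_0)^2.
\]
If $\a=D_pL$, then also
\[
0\leq\E\left[\fint_{\cu_N}L(\nabla v,x)\,dx\right]-\overline L(\xi)\leq(\LL/N)^\alpha(|\xi|+\M_0)^2.
\]
If $\kk=1$ and $d\geq3$, the factor $(\LL/N)^\alpha$ may be replaced by $C\Lambda^{12}N^{-1/7}$.
\end{theorem}

We have not optimized the exponents, but a power of $\Lambda$ is necessary. Take $L=\frac12\mu(x_1)|p|^2$, where $\mu$ is periodic and equals $1$ and $\Lambda$ on the two halves of its period. Then $\overline L(e_1)\leq1$. By the trace inequality in the stiff layers along the lateral boundary, the average energy of $v$ for $\xi=e_1$ is at least $c\Lambda/N$. Thus $\LL\geq c\Lambda$.

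\subsection{Outline of the paper}
In Section~\ref{s.prelim} we introduce a quantity $J$ which measures the homogenization error. In Section~\ref{s.conc} we bound $J$ in terms of the largest energy of a block, and treat scalar equations in $d\geq3$. Section~\ref{s.cont} contains the continuation argument. The theorems are proved in Section~\ref{s.proofs}.

\section{Preliminaries}\label{s.prelim}

\subsection{Notation}
Cubes have sides parallel to the axes. We write $(f)_Q:=\fint_Qf$, and $f_r(x)$ denotes the average of $f$ over the cube of side $r$ centered at $x$. We may assume that $\Lambda$ is an integer. Since $\Lambda\geq2$, constants can be absorbed into powers of $\Lambda$.

The substitution $\a\mapsto\M^{-1}\a(\M\,\cdot\,,\cdot)$ preserves (A1) and divides $\M_0$ by $\M$. We use it to reduce to the case $\M_0\leq1$, in which
\begin{equation}\label{e.coer}
1+p\cdot\a(p,x)\geq\tfrac12(1+|p|^2),\qquad p\cdot\a(p,x)\geq-\tfrac14,\qquad|\a(p,x)|\leq\Lambda(1+|p|).
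\end{equation}
Taking $p=F_\xi$ and averaging shows that the first two inequalities also hold for $\ahom$.

\subsection{A subadditive quantity}
A \emph{test pair} with mean $(\xi,q)$ in a cube $Q$ is a pair
\[
V=\xi+\nabla\varphi,\qquad G=q+\mathbf h,
\]
where $\varphi\in H^1_0(Q)$ and $\mathbf h\in L^2(Q)$ is orthogonal to $\nabla H^1(Q)$. The latter means that the extension of $\mathbf h$ by zero is divergence-free. The \emph{residual} of the pair is $\res:=\a(V,\cdot)-G$. We define
\[
J(Q,\xi,q):=\inf\|\res\|_{\uL(Q)}^2,\qquad J(Q,\xi):=J(Q,\xi,\ahom(\xi)),
\]
with the infimum over all such pairs. This is a least-squares relative of the quantities used in~\cite{AM}. It is $\F(Q)$--measurable, and
\begin{equation}\label{e.Jlip}
|J(Q,\xi,q)^{1/2}-J(Q,\xi',q')^{1/2}|\leq\Lambda|\xi-\xi'|+|q-q'|.
\end{equation}
If $\{Q_i\}$ is a possibly empty family of disjoint subcubes of $Q$, then gluing test pairs gives
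\begin{equation}\label{e.subadd}
J(Q,\xi)\leq\sum_i\frac{|Q_i|}{|Q|}J(Q_i,\xi)+9\Lambda^2(|\xi|+\M_0)^2\,\frac{|Q\setminus\bigcup_iQ_i|}{|Q|}.
\end{equation}

Given a solution $u$ of~\eqref{e.pde} in $Q$, we always write $\sigma:=\a(\nabla u,\cdot)$ and
\begin{equation}\label{e.PSe}
P:=(\nabla u)_Q,\qquad S:=(\sigma)_Q,\qquad e:=(\nabla u\cdot\sigma)_Q.
\end{equation}
For every test pair, integration by parts gives
\begin{equation}\label{e.ibp}
(V\cdot\sigma)_Q=\xi\cdot S,\qquad(G\cdot\nabla u)_Q=q\cdot P,\qquad(V\cdot G)_Q=\xi\cdot q.
\end{equation}

\begin{lemma}\label{l.basic}
Let $D:=e-\xi\cdot S-q\cdot P+\xi\cdot q$. Every test pair with mean $(\xi,q)$ satisfies
\begin{equation}\label{e.basic}
\|\nabla u-V\|^2_{\uL(Q)}\leq2D+\|\res\|^2_{\uL(Q)}.
\end{equation}
Moreover, $2D+J(Q,\xi,q)\geq0$ and $|S-q|^2\leq4\Lambda^2(D+J(Q,\xi,q))$.
\end{lemma}
\begin{proof}
By~\eqref{e.ibp} and (A1),
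\[
D=\fint_Q(\sigma-G)\cdot(\nabla u-V)\geq\fint_Q|\nabla u-V|^2-\fint_Q|\res||\nabla u-V|,
\]
which gives~\eqref{e.basic}. Since $|S-q|\leq\Lambda\|\nabla u-V\|_{\uL(Q)}+\|\res\|_{\uL(Q)}$, the other assertions follow by taking the infimum.
\end{proof}

If $\nabla u=F_\xi$ and $Q=\cu_N$, then $\E[D]=0$ and $\E[S]=\ahom(\xi)$. The lemma and~\eqref{e.Jlip} therefore show that, for every deterministic $q$,
\begin{equation}\label{e.identify}
\E[J(\cu_N,\xi)]\leq C\Lambda^2\,\E[J(\cu_N,\xi,q)].
\end{equation}

The next lemma is a quantitative form of the div-curl lemma.

\begin{lemma}\label{l.comm}
Let $u$ be a solution in $B_s$ and $r\leq s/4d$. Let $\chi$ be supported in $B_{3s/4}$, with $0\leq\chi\leq1$, $\chi=1$ in $B_{s/2}$ and $|\nabla\chi|\leq C/s$. Then
\[
\left|\int\chi\bigl((\nabla u\cdot\sigma)_r-\nabla u_r\cdot\sigma_r\bigr)\right|\leq\frac{Cr}{s}\|\nabla u\|_{L^2(B_s)}\|\sigma\|_{L^2(B_s)}.
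\]
\end{lemma}
\begin{proof}
The expression in parentheses is the divergence of $(u\sigma)_r-u_r\sigma_r$. By the Poincar\'e inequality, this field is bounded pointwise by $Cr\,(|\nabla u|^2)_r^{1/2}(|\sigma|^2)_r^{1/2}$.
\end{proof}

\subsection{Two concentration estimates}

\begin{lemma}\label{l.LD}
Suppose that $\M_0\leq1$ and that, for some $N\in\N$ and $\delta\leq1$, we have $\E[J(\cu_N,\xi)]\leq\delta(|\xi|+\M_0)^2$ for all $\xi$. Let $\kappa\geq\Lambda$ and $R>0$. Then, outside an event of probability at most $\kappa^C\exp(-\kappa^{-C}(R/N)^d)$,
\[
J(Q,\xi)\leq\delta(|\xi|+1)^2+\kappa^{-2}
\]
for all $|\xi|\leq\kappa^d$ and all cubes $Q\subseteq B_R$ of side at least $R/\kappa$.
\end{lemma}
\begin{proof}
Let $C_1$ be large, and let $m$ be the largest multiple of $N$ not exceeding $\kappa^{-C_1}R$. If $m=0$, the statement is vacuous. Consider the cubes $z+\cu_m$, $z\in m\Zd$, which meet $B_R$, and a $\kappa^{-C_1}$--net of the slopes $|\xi|\leq\kappa^d$. There are at most $\kappa^C$ choices of a cube and a slope.

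For each choice, $J(z+\cu_m,\xi)$ is at most the average of $(m/N)^d$ translates of $J(\cu_N,\xi)$. These are bounded by $C\kappa^{2d+2}$ and split into $2^d$ families of independent variables. By Hoeffding's inequality and a union bound, all of these averages are at most $\delta(|\xi|+1)^2+\kappa^{-C_1}$, outside an event of the stated probability. A cube $Q$ as in the statement is a union of cubes $z+\cu_m$, up to a fraction $C\kappa^{1-C_1}$ of its volume. We conclude by~\eqref{e.subadd} and~\eqref{e.Jlip}.
\end{proof}

\begin{lemma}\label{l.tal}
Let $X$ and $c_i\geq0$ be bounded functions of a sequence $\zeta=(\zeta_i)$ of independent random variables. If $|X(\zeta)-X(\zeta')|^2\leq\sum_{i:\,\zeta_i\neq\zeta_i'}c_i(\zeta)$ for all $\zeta,\zeta'$, then
\[
\operatorname{var}[X]\leq C\,\E\Bigl[\sum_ic_i^2\Bigr]^{1/2}.
\]
\end{lemma}
\begin{proof}
Suppose first that there are finitely many variables. Talagrand's inequality~\cite[Theorem 4.1.1]{T} states that
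\[
\E\left[e^{d_A^2/4}\right]\leq\frac1{\P[A]},\qquad\mbox{where}\quad d_A(\zeta):=\sup_{w\geq0,\ \sum w_i^2\leq1}\ \inf_{\zeta'\in A}\sum_{i:\,\zeta_i\neq\zeta'_i}w_i.
\]
Let $m$ be a median of $X$ and $A:=\{X\leq m\}$. The hypothesis gives $(X-m)_+^2\leq(\sum_ic_i^2)^{1/2}d_A$. We apply the Cauchy--Schwarz inequality and argue in the same way for $-X$. In general, we use this bound conditionally on $(\zeta_i)_{i>n}$ and let $n\to\infty$. The conditional expectation of $X$ converges to $\E[X]$ in $L^2$ by the zero-one law.
\end{proof}

\section{Homogenization in the absence of energy concentration}\label{s.conc}

\subsection{Setup}\label{ss.setup}
We fix $\xi$ and assume that $|\xi|+\M_0\leq1$. Let $t\geq2$, $\ell$ and $R$ be positive integers such that $t\ell$ divides $R$. We set
\[
r:=R/t,\qquad\varrho:=\Lambda R,\qquad\omega_y(x):=c_d\,\varrho^{-d}e^{-|x-y|/\varrho},
\]
with $c_d$ chosen so that $\int\omega_y=1$. The massive corrector $\phi$ is the solution of
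\begin{equation}\label{e.massive}
R^{-2}\phi-\nabla\cdot\a(\xi+\nabla\phi,x)=0\quad\mbox{in }\Rd
\end{equation}
whose $H^1$ norm on unit cubes is uniformly bounded. We write $F:=\xi+\nabla\phi$, $\sigma:=\a(F,\cdot)$ and $Y:=(\phi/R,\sigma)$.

Let $\a'$ be a second operator satisfying (A1) and (A2), with corresponding objects $\phi',F',Y'$. Put $w:=\phi-\phi'$ and $\mathbf f:=\a(F,\cdot)-\a'(F,\cdot)$. Testing the difference of the equations with $\omega_yw$, and using (A1) for $\a'$ and $|\nabla\omega_y|\leq\omega_y/\Lambda R$, we get
\[
\int\omega_y\left(R^{-2}|w|^2+|\nabla w|^2\right)\leq\int\omega_y\left(|\mathbf f||\nabla w|+R^{-1}|w|\left(|\nabla w|+|\mathbf f|\right)\right).
\]
Hence the left side is at most $C\int\omega_y|\mathbf f|^2$. This estimate gives the uniqueness of $\phi$ and, applied to Dirichlet problems in large balls, its existence. Comparison with the identity operator, whose corrector vanishes, gives
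\begin{equation}\label{e.energy}
\int\omega_y\left(1+R^{-2}|\phi|^2+|F|^2\right)\leq C\Lambda^2.
\end{equation}
If $\a=\a'$ for $x$ outside a set $A$, we obtain
\begin{equation}\label{e.stab}
\int\omega_y\left(|F-F'|^2+|Y-Y'|^2\right)\leq C\Lambda^4\int_A\omega_y(1+|F|^2).
\end{equation}

The cubes $z+\cu_\ell$, $z\in\ell\Zd$, are called \emph{blocks}. The \emph{corridors} are the unit lattice cubes which touch the boundary of a block. Let $\tilde\a(p,x):=p$ in the corridors and $\tilde\a:=\a$ elsewhere. By (P1) and (P2), the restrictions of $\tilde\a$ to the blocks are independent and identically distributed. Let $\tilde\phi,\tilde F,\tilde Y$ be the objects associated with $\tilde\a$. The field $F$ is $\Zd$--stationary and the corridors occupy a fraction at most $C/\ell$ of each block. Therefore~\eqref{e.energy} and~\eqref{e.stab} give
\begin{equation}\label{e.corr}
\E\left[\int\omega_y\left(|F-\tilde F|^2+|Y-\tilde Y|^2\right)\right]\leq C\Lambda^6\ell^{-1}.
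\end{equation}
We measure the concentration of energy by
\[
\mu:=\sup_{y\in\Rd}\E\left[\sup_{Q\text{ block}}\int_Q\omega_y(1+|\tilde F|^2)\right].
\]

\subsection{The main estimate}

\begin{proposition}\label{p.conc}
For every integer $N\geq t^2R$,
\[
\E[J(\cu_N,\xi)]\leq C\Lambda^{10}(t^{-2}+\ell^{-1})+C\Lambda^9(\Lambda t)^d\mu^{1/2}.
\]
\end{proposition}
\begin{proof}
\emph{Step 1.} We show that
\begin{equation}\label{e.theta}
\theta:=\left\langle|Y_r-\langle Y\rangle|^2\right\rangle\leq C\Lambda^6\ell^{-1}+C\Lambda^5(\Lambda t)^d\mu^{1/2}.
\end{equation}
Fix $y$. For every $f$ we have $|f_r(y)|^2\leq C(\Lambda t)^d\int\omega_y|f|^2$. By~\eqref{e.stab}, each component of $\tilde Y_r(y)$, as a function of the blocks, satisfies the hypothesis of Lemma~\ref{l.tal} with
\[
c_Q:=C\Lambda^4(\Lambda t)^d\int_Q\omega_y(1+|\tilde F|^2).
\]
By~\eqref{e.energy}, $\E[\sum_Qc_Q^2]\leq C\Lambda^{10}(\Lambda t)^{2d}\mu$. Since $r$ is a multiple of $\ell$, the expectation of $\tilde Y_r(y)$ is $\langle\tilde Y\rangle$. This proves~\eqref{e.theta} with $\tilde Y$ in place of $Y$. Averaging~\eqref{e.corr} over $y$ gives $\langle|Y-\tilde Y|^2\rangle\leq C\Lambda^6/\ell$, and~\eqref{e.theta} follows.

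Equation~\eqref{e.massive} implies $\langle\phi\rangle=0$. Setting $q:=\langle\sigma\rangle$ and using the Poincar\'e inequality, we deduce
\begin{equation}\label{e.small}
R^{-2}\langle|\phi|^2\rangle+\langle|\sigma_r-q|^2\rangle\leq C\theta+C\Lambda^2t^{-2}.
\end{equation}

\emph{Step 2.} We construct the first member of a test pair in $\cu_N$. Let $0\leq\chi\leq1$ vanish within distance $R$ of $\partial\cu_N$, equal one at distance greater than $2R$, and satisfy $|\nabla\chi|\leq C/R$. Let $A$ be the set of points of $\cu_N$ within distance $4R$ of the boundary, so that $|A|\leq Ct^{-2}|\cu_N|$. For $V:=\xi+\nabla(\chi\phi)$, stationarity,~\eqref{e.energy} and~\eqref{e.small} give
\[
\E\left[\|\a(V,\cdot)-\sigma\|^2_{\uL(\cu_N)}\right]\leq C\Lambda^2\theta+C\Lambda^4t^{-2}.
\]

\emph{Step 3.} We take $\mathbf h$ to be the projection of $\sigma-q$ onto the orthogonal complement of $\nabla H^1(\cu_N)$, and $G:=q+\mathbf h$. Then $\|\sigma-G\|_{L^2(\cu_N)}$ is the supremum of $\int(\sigma-q)\cdot\nabla\psi$ over all $\psi\in H^1(\cu_N)$ with $\|\nabla\psi\|_{L^2}\leq1$. Given such a $\psi$, write
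\[
\nabla\psi=\nabla\bigl(\chi(\psi-\psi_r)\bigr)+\chi\nabla\psi_r+\bigl((1-\chi)\nabla\psi-(\psi-\psi_r)\nabla\chi\bigr).
\]
By~\eqref{e.massive} and the Poincar\'e inequality, the first term contributes at most $CrR^{-2}\|\phi\|_{L^2(\cu_N)}$. In the second we move the average onto $\chi(\sigma-q)$. The third is supported in $A$ and has $L^2$ norm at most $C$. Thus
\[
\|\sigma-G\|_{L^2(\cu_N)}\leq CrR^{-2}\|\phi\|_{L^2(\cu_N)}+\|\sigma_r-q\|_{L^2(\cu_N)}+C\|\sigma-q\|_{L^2(A)}.
\]
Since $\langle|\sigma|^2\rangle\leq C\Lambda^4$, we get $\E[\|\sigma-G\|^2_{\uL(\cu_N)}]\leq C\theta+C\Lambda^4t^{-2}$. Combining this with Step~2 yields $\E[J(\cu_N,\xi,q)]\leq C\Lambda^2\theta+C\Lambda^4t^{-2}$. We conclude by~\eqref{e.identify} and~\eqref{e.theta}.
\end{proof}

\subsection{Scalar equations in dimensions $d\geq3$}

\begin{proposition}\label{p.scalar}
If $\kk=1$ and $d\geq3$, then for every $N\in\N$ and every $\xi$,
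\[
\E[J(\cu_N,\xi)]\leq C\Lambda^{12}N^{-1/7}(|\xi|+\M_0)^2.
\]
\end{proposition}
\begin{proof}
By scaling, we may assume that $|\xi|+\M_0=1$.

\emph{Step 1.} We show that $|\tilde\phi|\leq C\Lambda\varrho$. For $k\geq0$, let $w:=(\tilde\phi-k)_+$ and
\[
a(k):=\sup_y\frac{|\{\tilde\phi>k\}\cap B_\varrho(y)|}{|B_\varrho|}.
\]
Testing the equation with $\omega_yw$ and using $|\tilde\a(\xi,x)|\leq\Lambda$ gives
\[
\int\omega_y\left(R^{-2}w^2+|\nabla w|^2\right)\leq\int_{\{\tilde\phi>k\}}\omega_y\left(\Lambda|\nabla w|+R^{-1}w(|\nabla w|+1)\right).
\]
The left side is therefore at most $C\Lambda^2a(k)$. By the Sobolev inequality in $B_\varrho(y)$, for every $h>k$,
\[
(h-k)^2a(h)^{1-2/d}\leq C\Lambda^2\varrho^2a(k).
\]
The De Giorgi iteration yields $a(C\Lambda\varrho)=0$. The same argument applies to $-\tilde\phi$.

\emph{Step 2.} The conclusion. By Step~1 and the Caccioppoli inequality, in which the massive term has a favorable sign, every block $Q$ satisfies $\fint_Q(1+|\tilde F|^2)\leq C\Lambda^4\varrho^2\ell^{-2}$. Hence
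\[
\mu\leq C\Lambda^4(\ell/\varrho)^{d-2}.
\]
Let $t$ be the largest integer with $\Lambda^5t^{14}\leq N$. If $t<2$, the claim follows from~\eqref{e.subadd}. Otherwise take $\ell:=t^2$ and $R:=\Lambda^5t^{12}$. Since $d\geq3$,
\[
(\Lambda t)^d\mu^{1/2}\leq C\Lambda^{8-2d}t^{10-4d}\leq C\Lambda^2t^{-2}.
\]
Proposition~\ref{p.conc} gives $\E[J(\cu_N,\xi)]\leq C\Lambda^{11}t^{-2}\leq C\Lambda^{12}N^{-1/7}$.
\end{proof}

\section{Continuation in the contrast}\label{s.cont}

Two admissible operators $\a,\a'$, defined on the same probability space and having the same constants $\Lambda$ and $\M_0$, are called \emph{neighbors} if there is $\lambda\geq1$ such that both are strongly monotone with constant $\lambda$ and
\[
|\a(p,x)-\a'(p,x)|\leq\lambda|p|+\M_0.
\]
We denote by $J'$ and $\ahom'$ the objects associated with $\a'$.

\subsection{A large-scale hole-filling inequality}
In this subsection $\M_0\leq1$ and $u$ is a solution for the operator $\a$. We use the notation~\eqref{e.PSe}. Given $K\geq1$, $n\in\N$, a cube $Q$ and a slope $\xi$, we consider the inequality
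\begin{equation}\label{e.cg}
\xi\cdot S+q\cdot P\leq K(e+\xi\cdot q)+2(K-1)+n^{-1}(|\xi|+1)^2,\qquad q:=\ahom'(\xi).
\end{equation}

\begin{lemma}\label{l.cg}
\emph{(i)} If $\a,\a'$ are neighbors and $J'(Q,\xi)\leq(|\xi|+1)^2+1$, then~\eqref{e.cg} holds with a universal constant $K$.

\emph{(ii)} If $\a'=\a$ and $J(Q,\xi)\leq2n^{-1}(|\xi|+1)^2$, then~\eqref{e.cg} holds with $K=1$.
\end{lemma}
\begin{proof}
Part (ii) is the inequality $2D+J\geq0$ of Lemma~\ref{l.basic}. For (i), the monotonicity of $\a$ gives, for all $p,v$ and with $x$ omitted,
\[
\a(p)\cdot v+\a'(v)\cdot p\leq\a(p)\cdot p+\a'(v)\cdot v+(\a'(v)-\a(v))\cdot(p-v).
\]
We have $1+\a(p)\cdot p\geq\frac12(1+\lambda|p|^2)$, and likewise for $\a'$. Since the last term above is at most $(\lambda|v|+1)(|p|+|v|)$, we obtain, with a universal constant,
\begin{equation}\label{e.pt}
\a(p)\cdot v+\a'(v)\cdot p\leq C\left(2+\a(p)\cdot p+\a'(v)\cdot v\right).
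\end{equation}
Take a test pair for $\a'$ with mean $(\xi,q)$ and $\|\res\|^2_{\uL(Q)}\leq J'(Q,\xi)+1$. By~\eqref{e.coer}, this is at most $C(1+\xi\cdot q)$. Since $(\a'(V)\cdot V)_Q=\xi\cdot q+(\res\cdot V)_Q$, we get from~\eqref{e.coer} and Young's inequality that $1+(\a'(V)\cdot V)_Q\leq C(1+\xi\cdot q)$. By~\eqref{e.ibp} and~\eqref{e.pt},
\[
\xi\cdot S+q\cdot P=\fint_Q\left(\sigma\cdot V+\a'(V)\cdot\nabla u-\res\cdot\nabla u\right)\leq K_0(2+e+\xi\cdot q)
\]
with $K_0$ universal. As $e+\xi\cdot q\geq-\frac12$, this implies~\eqref{e.cg} with $K=K_0+2$.
\end{proof}

The point of the next lemma is that $\Lambda$ appears only together with the small factor~$n^{-1}$. We write
\[
E(s):=\int_{B_s}(1+\nabla u\cdot\sigma).
\]

\begin{lemma}[Hole filling]\label{l.hole}
Let $n\geq C$ be an integer, let $s=n^2m$, and let $u$ be a solution in $B_s$. Suppose that~\eqref{e.cg} holds for all cubes $Q\subseteq B_s$ of side $m$ and all $|\xi|\leq C\Lambda(m^{-d}E(s))^{1/2}$. Then
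\[
E(m)\leq CK(K-1)\bigl(E(s)-E(m)\bigr)+CK^2\Lambda^2n^{-1}E(s).
\]
\end{lemma}
\begin{proof}
\emph{Step 1.} Let $Q$ be the cube of side $r:=nm$ centered at a point $x\in B_{3s/4}$. Let $P,S,e$ be as in~\eqref{e.PSe}, and let
\[
\hat e:=|Q|^{-1}\int_{Q\setminus B_m}\nabla u\cdot\sigma
\]
be the average energy with the hole $B_m$ removed. We claim that
\begin{equation}\label{e.PS}
P\cdot S\leq K^2\hat e+2K(K-1)+CK^2\Lambda^2n^{-1}(1+e).
\end{equation}
The map $\xi\mapsto\xi+\ahom'(\xi)$ is continuous and strongly monotone, hence onto. Choose $\xi$ so that $\xi+q=(P+S)/K$, where $q=\ahom'(\xi)$. Then $(P/K-\xi)\cdot(S/K-q)=-|P/K-\xi|^2\leq0$, so
\begin{equation}\label{e.minty}
K^{-1}P\cdot S\leq\xi\cdot S+q\cdot P-K\xi\cdot q.
\end{equation}
By~\eqref{e.coer} and the bound on $\ahom'(0)$, we have $|\xi|+|q|\leq C\Lambda(1+e)^{1/2}$. In particular $\xi$ lies in the range where~\eqref{e.cg} is assumed.

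Divide $Q$ into $n^d$ cubes of side $m$. At most $3^d$ of them meet $B_m$. By the Cauchy--Schwarz inequality, their contribution to $\xi\cdot S+q\cdot P$ is at most $C\Lambda^2n^{-d/2}(1+e)$. On the others we use~\eqref{e.cg}. Since $\nabla u\cdot\sigma\geq-\frac14$ and $\xi\cdot q\geq-\frac14$, summing gives
\[
\xi\cdot S+q\cdot P\leq K(\hat e+\xi\cdot q)+2(K-1)+CK\Lambda^2n^{-1}(1+e).
\]
Together with~\eqref{e.minty}, this proves~\eqref{e.PS}.

\emph{Step 2.} We integrate~\eqref{e.PS} in $x$ against the cutoff $\chi$ of Lemma~\ref{l.comm}. By that lemma and~\eqref{e.coer}, replacing $P\cdot S$ by $e$ costs at most $C\Lambda n^{-1}E(s)$. Thus
\[
\int\chi(e-\hat e)\leq\int\chi\left((K^2-1)\hat e+2K(K-1)\right)+CK^2\Lambda^2n^{-1}E(s).
\]
The left side equals $E(m)-|B_m|$, and $|B_m|\leq Cn^{-1}E(s)$. Since $1+\nabla u\cdot\sigma\geq\frac34$, the integral on the right is at most $CK(K-1)(E(s)-E(m))$.
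\end{proof}

We now fix $n:=\lceil C\Lambda^4\rceil$, with $C$ sufficiently large. Lemma~\ref{l.hole} gives $E(m)\leq(1-c)E(s)$ when $K$ is the constant of Lemma~\ref{l.cg}(i), and $E(m)\leq n^{-1/2}E(s)$ when $K=1$. Hence, in the two cases of Lemma~\ref{l.cg},
\begin{equation}\label{e.decay}
E(n^{-2}s)\leq n^{-2\gamma}E(s),\qquad\mbox{where}\quad\gamma:=\begin{cases}c/\log\Lambda&\mbox{in case (i)},\\ 1/4&\mbox{in case (ii)}.\end{cases}
\end{equation}
We take $c$ small enough that $\gamma\leq\frac14$.

\subsection{The continuation step}

\begin{proposition}\label{p.step}
Suppose that $\E[J'(\cu_N,\xi)]\leq\delta(|\xi|+\M_0)^2$ for some $N\in\N$ and all $\xi$, and that either
\begin{enumerate}
\item[(i)] $\a$ and $\a'$ are neighbors and $\delta=1$, or
\item[(ii)] $\a'=\a$ and $\delta=n^{-1}$.
\end{enumerate}
Let $\gamma$ be as in~\eqref{e.decay}. Then, for all integers $t\geq\Lambda$ and $N'\geq Nt^{C/\gamma}$ and all $\xi$,
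\[
\E[J(\cu_{N'},\xi)]\leq C\Lambda^{10}t^{-2}(|\xi|+\M_0)^2.
\]
\end{proposition}
\begin{proof}
The hypotheses are invariant under scaling, so we may fix $\xi$ with $|\xi|+\M_0=1$. With large integers $C_1$ and $C_2$, set
\[
\kappa:=t^{2\lceil C_1/\gamma\rceil},\qquad R:=N\kappa^{C_2},\qquad\ell:=R/\kappa,\qquad s:=R/\kappa^{1/2}.
\]
We use the notation of Section~\ref{ss.setup}. Call $z\in R\Zd$ \emph{good} if $J'(Q,\xi')\leq\delta(|\xi'|+1)^2+\kappa^{-2}$ for all $|\xi'|\leq\kappa^d$ and all cubes $Q\subseteq B_{2dR}(z)$ of side at least $\ell$. By Lemma~\ref{l.LD}, if $C_2$ is large then each $z$ is good with probability at least $1-\kappa^{-1}$.

\emph{Step 1.} We show that, if $z$ is good, then every block $Q\subseteq z+\cu_R$ satisfies
\begin{equation}\label{e.block}
\int_Q(1+|F|^2)\leq C\Lambda^5\varrho^d\kappa^{-\gamma/2}.
\end{equation}
We center all balls at the center of $Q$. Let $u$ solve~\eqref{e.pde} in $B_s$ with the boundary values of $\xi x+\phi(x)$. By monotonicity, the Poincar\'e inequality and~\eqref{e.energy},
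\begin{equation}\label{e.replace}
\|\nabla u-F\|^2_{L^2(B_s)}\leq Cs^2R^{-4}\|\phi\|^2_{L^2(B_s)}\leq C\Lambda^2\varrho^d\kappa^{-1}.
\end{equation}
In particular $E(s)\leq C\Lambda^3\varrho^d$. For $C_1$ large, this implies $C\Lambda(\ell^{-d}E(s))^{1/2}\leq\kappa^d$. Since $z$ is good, Lemmas~\ref{l.cg} and~\ref{l.hole} apply at each of the radii $n^{-2i}s$, as long as $n^{-2(i+1)}s\geq\ell$. Iterating~\eqref{e.decay} yields
\[
E(d\ell)\leq C(n^2\ell/s)^\gamma E(s)\leq C\Lambda^2\kappa^{-\gamma/2}E(s).
\]
Together with~\eqref{e.coer} and~\eqref{e.replace}, this gives~\eqref{e.block}.

\emph{Step 2.} The conclusion. By~\eqref{e.energy}, for every $y$ and $z$,
\[
\int_{z+\cu_R}\omega_y(1+|F|^2)\leq C\Lambda^2e^{-|y-z|/\varrho}.
\]
The sum of the right side over $z\in R\Zd$ is at most $C\Lambda^{d+2}$. We use this bound for the points $z$ which are not good, and~\eqref{e.block} for the others. Passing from $F$ to $\tilde F$ by~\eqref{e.corr}, and using $\ell\geq\kappa$, we obtain
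\[
\mu\leq C\Lambda^5\kappa^{-\gamma/2}+C\Lambda^{d+2}\kappa^{-1}+C\Lambda^6\ell^{-1}\leq Ct^{d+4-C_1}.
\]
If $C_1$ is large, then $(\Lambda t)^d\mu^{1/2}\leq Ct^{-2}$. We conclude by Proposition~\ref{p.conc}.
\end{proof}

\begin{proposition}\label{p.key}
There exist $\beta(\data)>0$ and a length $\LL_0$ of the form~\eqref{e.L} such that, for every admissible $\a$, every $N\in\N$ and every $\xi$,
\[
\E[J(\cu_N,\xi)]\leq(\LL_0/N)^\beta(|\xi|+\M_0)^2.
\]
\end{proposition}
\begin{proof}
If $\kk=1$ and $d\geq3$, this is Proposition~\ref{p.scalar}. In general, let $k_*$ be the least integer with $2^{1-k_*}\Lambda\leq1$, and define
\[
\a_0(p,x):=\Lambda p,\qquad\a_k(p,x):=\a(p,x)+2^{1-k}\Lambda p\quad(1\leq k\leq k_*),\qquad\a_{k_*+1}:=\a.
\]
These operators are admissible with $2\Lambda$ in place of $\Lambda$. The operators $\a_k$ and $\a_{k+1}$ are neighbors, with $\lambda=\max\{1,2^{-k}\Lambda\}$. For $\a_0$ the quantity $J$ vanishes.

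We apply case (i) of Proposition~\ref{p.step} successively along the chain, with $t=\lceil C\Lambda^7\rceil$. Each application produces the precision $\delta=n^{-1}$ and multiplies the scale by at most $\exp(C\log^2\Lambda)$. Since $k_*\leq C\log\Lambda$, the hypothesis of case (ii) holds for $\a$ at a scale $N_0\leq\exp(C\log^3\Lambda)$. Case (ii) then gives
\[
\E[J(\cu_N,\xi)]\leq C\Lambda^{10}(N_0/N)^{c}(|\xi|+\M_0)^2\qquad\mbox{for }N\geq N_0\Lambda^C.
\]
For smaller $N$ we use~\eqref{e.subadd}.
\end{proof}

\section{Proofs of the main results}\label{s.proofs}

We take $\LL\geq\Lambda^A\LL_0$, with $A(\data)$ sufficiently large.

\subsection{Finite-volume approximation}

\begin{proof}[Proof of Theorem~\ref{t.finite}]
Let $(V,G)$ be any test pair in $\cu_N$ with mean $(\xi,q)$, where $q=\ahom(\xi)$. By monotonicity, $\|\nabla v-V\|_{\uL(\cu_N)}\leq\|\res\|_{\uL(\cu_N)}$. We apply~\eqref{e.basic} with $\nabla u=F_\xi$, take the infimum over test pairs and use $\E[D]=0$. This gives
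\[
\E\left[\|\nabla v-F_\xi\|^2_{\uL(\cu_N)}\right]\leq4\,\E[J(\cu_N,\xi)].
\]
If $\a=D_pL$, then uniform convexity gives
\begin{align*}
L(V,\cdot)-L(F_\xi,\cdot)&\leq(G+\res)\cdot(V-F_\xi)-\tfrac12|V-F_\xi|^2\leq G\cdot(V-F_\xi)+\tfrac12|\res|^2,\\
L(\nabla v,\cdot)-L(F_\xi,\cdot)&\geq\sigma_\xi\cdot(\nabla v-F_\xi).
\end{align*}
The average of $G\cdot(V-F_\xi)$ over $\cu_N$ is $q\cdot(\xi-(F_\xi)_{\cu_N})$, which has zero expectation. The average of $\sigma_\xi\cdot(\nabla v-F_\xi)$ also has zero expectation. Since $v$ is the minimizer, the expected excess of energy lies between $0$ and $\frac12\E[J(\cu_N,\xi)]$. We conclude by Propositions~\ref{p.scalar} and~\ref{p.key}.
\end{proof}

\subsection{The minimal scale}
From now on we normalize $\M=1$, so that $\M_0\leq1$.

\begin{lemma}\label{l.minscale}
There exist $C_0(\data)$ and a random variable $\X\geq1$ with $\X\leq\O_d(C)$ such that, whenever $\kappa\geq\Lambda$ and $R\geq\LL_0\X\kappa^{C_0}$,
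\begin{equation}\label{e.good}
J(Q,\xi)\leq\kappa^{-2}\quad\mbox{for all $|\xi|\leq\kappa^d$ and all cubes $Q\subseteq B_R$ of side at least $R/\kappa$}.
\end{equation}
\end{lemma}
\begin{proof}
Apply Lemma~\ref{l.LD} with $2\kappa$ in place of $\kappa$ and with $N=\lceil\LL_0\kappa^C\rceil$. By Proposition~\ref{p.key}, the probability that~\eqref{e.good} fails is at most $\kappa^{C_1}\exp(-(R/\LL_0\kappa^{C_1})^d)$ for some $C_1(\data)$. Define
\[
\X:=1\vee\sup\left\{\frac R{\LL_0\kappa^{C_1+1}}\,:\,R,\kappa\in2^{\N},\ \kappa\geq\Lambda,\ \eqref{e.good}\mbox{ fails}\right\}.
\]
For $s\geq1$, summing first over $R$ gives
\[
\P[\X>s]\leq C\sum_{\kappa\in2^\N}\kappa^{C_1}\exp(-(s\kappa)^d)\leq C\exp(-s^d).
\]
Finally,~\eqref{e.good} for $(R,\kappa)$ follows from~\eqref{e.good} for the dyadic pair $(R',\kappa')$ with $R\leq R'<2R$ and $2\kappa\leq\kappa'<4\kappa$.
\end{proof}

\subsection{The Dirichlet problem}

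\begin{proof}[Proof of Theorem~\ref{t.homog}]
Here $C$ may depend on $U$. We omit the argument $x/\ep$ of $\a$. By monotonicity,
\[
\|\nabla u^\ep-\nabla\overline u\|_{L^2(U)}\leq\|\a(\nabla\overline u)-\ahom(\nabla\overline u)\|_{L^2(U)}\leq C\Lambda,
\]
which proves the theorem if $\LL\X\ep\geq1$. Otherwise let $\kappa:=(\LL_0\X\ep)^{-1/C_0}$. This is at least a large power of $\Lambda$, and~\eqref{e.good} holds with $R=1/\ep$.

Consider the cubes $Q\subseteq U$ of a grid of mesh $1/\kappa$ which lie at distance at least $h:=\kappa^{-1/2}$ from $\partial U$. Let $\xi_Q:=(\nabla\overline u)_Q$, so that $|\xi_Q|\leq C\kappa^{d/2}\leq\kappa^d$. The Caccioppoli inequality for difference quotients bounds the $L^2$ norm of $\nabla^2\overline u$ on the union of these cubes by $C\Lambda/h$. Hence
\[
\sum_Q\|\nabla\overline u-\xi_Q\|^2_{L^2(Q)}\leq C\Lambda^2\kappa^{-1}.
\]
The remaining part of $U$ has measure at most $Ch$. By H\"older's inequality, the $L^2$ norm of $1+|\nabla\overline u|$ there is at most $C\kappa^{-\delta/12}$.

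In each $Q$, choose a test pair $(\xi_Q+\nabla\varphi_Q,\,\ahom(\xi_Q)+\mathbf h_Q)$ whose residual has $\uL(Q)$ norm at most $2/\kappa$. Set
\[
T:=\overline u+\sum_Q\varphi_Q,\qquad G:=\ahom(\nabla\overline u)+\sum_Q\mathbf h_Q.
\]
Then $T-u^\ep\in H^1_0(U)$ and $G$ is divergence-free. The preceding estimates show that $\|\a(\nabla T)-G\|_{L^2(U)}\leq C\Lambda^2\kappa^{-\delta/12}$. By monotonicity,
\[
\Lambda\|\nabla u^\ep-\nabla T\|_{L^2(U)}+\|\a(\nabla u^\ep)-G\|_{L^2(U)}\leq C\Lambda^3\kappa^{-\delta/12}.
\]
Testing the residual with $\nabla\varphi_Q$ gives $\|\nabla\varphi_Q\|_{\uL(Q)}\leq C\Lambda(1+|\xi_Q|)$, and then $\|\mathbf h_Q\|_{\uL(Q)}\leq C\Lambda^2(1+|\xi_Q|)$. Since $\varphi_Q\in H^1_0(Q)$ and $(\mathbf h_Q)_Q=0$, the Poincar\'e inequality yields
\[
\|T-\overline u\|_{L^2(U)}+\|G-\ahom(\nabla\overline u)\|_{H^{-1}(U)}\leq C\Lambda^2\kappa^{-1}.
\]
The theorem follows, for any $\alpha\leq1/(12C_0)$.
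\end{proof}

\subsection{The large-scale $C^{0,1}$ estimate}
We first approximate an arbitrary solution, without using any higher integrability of its gradient.

\begin{lemma}\label{l.approx}
Suppose that~\eqref{e.good} holds with $\kappa\geq C$, and let $u$ be a solution in $B_R$ with $\|\nabla u\|_{\uL(B_R)}\leq H$, where $1\leq H\leq\kappa^{1/2}$. Put $\eta:=C\Lambda^2H\kappa^{-1/2}$. Then there is a solution $\overline u$ of $\nabla\cdot\ahom(\nabla\overline u)=0$ in $B_{R/2}$ such that
\[
R^{-1}\|u-\overline u\|_{\uL(B_{R/2})}\leq\eta,\qquad\|\nabla\overline u\|_{\uL(B_{R/2})}\leq C\|\nabla u\|_{\uL(B_R)}+\eta.
\]
\end{lemma}
\begin{proof}
Let $m:=R/\kappa$. In $B_{3R/4}$ we have $|\nabla u_m|\leq C\kappa^{d/2}H\leq\kappa^d$. Lemma~\ref{l.basic}, applied with $\xi=P$ and $q=\ahom(P)$, gives the pointwise bound
\[
|\sigma_m-\ahom(\nabla u_m)|^2\leq4\Lambda^2\left((\nabla u\cdot\sigma)_m-\nabla u_m\cdot\sigma_m+\kappa^{-2}\right).
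\]
By Lemma~\ref{l.comm}, $\|\sigma_m-\ahom(\nabla u_m)\|_{\uL(B_{R/2})}\leq C\Lambda^2H\kappa^{-1/2}$. Let $\overline u$ be the homogenized solution in $B_{R/2}$ with boundary values $u_m$. Since $\sigma_m$ is divergence-free, monotonicity gives the same bound for $\|\nabla\overline u-\nabla u_m\|_{\uL(B_{R/2})}$. We conclude by the Poincar\'e inequality.
\end{proof}

We also need the following consequence of Moser's iteration. If $\kk=1$ and $\overline u$ is a homogenized solution in $B_{2s}$, then for every unit vector $\nu$ and every $k\in\R$,
\begin{equation}\label{e.moser}
\sup_{B_s}\,(\partial_\nu\overline u-k)_+\leq C\Lambda^d\|(\partial_\nu\overline u-k)_+\|_{\uL(B_{2s})}.
\end{equation}
Indeed, each difference quotient $w$ of $\overline u$ satisfies $\nabla\cdot\mathbf f=0$ for a field $\mathbf f$ with $\mathbf f\cdot\nabla w\geq|\nabla w|^2$ and $|\mathbf f|\leq\Lambda|\nabla w|$. The step of the iteration starting from $L^{p_j}$ costs a factor $(C2^j\Lambda)^{2/p_j}$. Here $p_j=2(\frac d{d-2})^j$ if $d\geq3$ and $p_j=2^{j+1}$ if $d=2$, so that $\sum_j2/p_j\leq d$.

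\begin{proof}[Proof of Theorem~\ref{t.lip}]
As in~\cite{AS} and in nonlinear potential theory~\cite{KM}, we sum comparison errors across scales. The quantity we propagate is the supremum of the gradient of the comparison function.

For those $j\geq0$ with $r_j:=16^{-j}R\geq r$, set
\[
\kappa_j:=(r_j/\LL_0\X)^{1/C_0},\qquad H:=C_1\Lambda^{d+1},\qquad\eta_j:=C\Lambda^2H\kappa_j^{-1/2},
\]
with $C_1$ chosen below. The $\kappa_j$ form a geometric sequence and are all at least $\Lambda^{A/C_0}$. Given $C_1$, we may therefore choose $A$ so large that $H\leq\kappa_j^{1/2}$ and that $\Lambda^{d+1}\sum_j\eta_j$ is as small as we like. It suffices to prove by induction that $\|\nabla u\|_{\uL(B_{r_j})}\leq H$. This is true for $j=0$.

Suppose that it holds for the indices $i\leq j$. Let $\overline u_i$ be given by Lemma~\ref{l.approx} in $B_{r_i/2}$, and put $K_i:=\|\nabla\overline u_i\|_{L^\infty(B_{r_i/8})}$. By~\eqref{e.moser}, $K_0\leq C\Lambda^d$. For $i<j$, both $\overline u_i$ and $\overline u_{i+1}$ are homogenized solutions in $B_{r_{i+1}/2}\subseteq B_{r_i/8}$. The Caccioppoli inequality for their difference gives
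\[
\|\nabla\overline u_{i+1}-\nabla\overline u_i\|_{\uL(B_{r_{i+1}/4})}\leq C\Lambda(\eta_i+\eta_{i+1}).
\]
In this ball, $(\partial_\nu\overline u_{i+1}-K_i)_+\leq|\nabla\overline u_{i+1}-\nabla\overline u_i|$ for every unit vector $\nu$. Applying~\eqref{e.moser} with $k=K_i$, we obtain
\[
K_{i+1}\leq K_i+C\Lambda^{d+1}(\eta_i+\eta_{i+1}).
\]
Hence $K_j\leq K_0+1$. Since $2r_{j+1}=r_j/8$, the Caccioppoli inequality for $u$ now yields
\[
\|\nabla u\|_{\uL(B_{r_{j+1}})}\leq C\Lambda\left(1+r_j^{-1}\|u-\overline u_j(0)\|_{\uL(B_{r_j/8})}\right)\leq C\Lambda(1+K_j+\eta_j)\leq C\Lambda^{d+1}.
\]
The last constant does not depend on $C_1$. Taking $C_1$ larger than it closes the induction.
\end{proof}

\begin{thebibliography}{99}
\small

\bibitem{AFK} S.~Armstrong, S.~J. Ferguson and T.~Kuusi. Homogenization, linearization and large-scale regularity for nonlinear elliptic equations. \emph{Comm. Pure Appl. Math.} 74 (2021).

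\bibitem{AFK2} S.~Armstrong, S.~J. Ferguson and T.~Kuusi. Higher-order linearization and regularity in nonlinear homogenization. \emph{Arch. Ration. Mech. Anal.} 237 (2020).

\bibitem{AK} S.~Armstrong and T.~Kuusi. Renormalization group and elliptic homogenization in high contrast. \emph{Invent. Math.} (2025).

\bibitem{AKL} S.~Armstrong, T.~Kuusi and A.~Loher. Homogenization at a polynomial scale in high contrast. arXiv:2609.27647.

\bibitem{AKM} S.~Armstrong, T.~Kuusi and J.-C. Mourrat. \emph{Quantitative stochastic homogenization and large-scale regularity}. Springer, 2019.

\bibitem{AM} S.~Armstrong and J.-C. Mourrat. Lipschitz regularity for elliptic equations with random coefficients. \emph{Arch. Ration. Mech. Anal.} 219 (2016).

\bibitem{AS} S.~Armstrong and C.~K. Smart. Quantitative stochastic homogenization of convex integral functionals. \emph{Ann. Sci. \'Ec. Norm. Sup\'er.} 49 (2016).

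\bibitem{DM} G.~Dal Maso and L.~Modica. Nonlinear stochastic homogenization and ergodic theory. \emph{J. Reine Angew. Math.} 368 (1986).

\bibitem{FN} J.~Fischer and S.~Neukamm. Optimal homogenization rates in stochastic homogenization of nonlinear uniformly elliptic equations and systems. \emph{Arch. Ration. Mech. Anal.} 242 (2021).

\bibitem{GO} A.~Gloria and F.~Otto. An optimal variance estimate in stochastic homogenization of discrete elliptic equations. \emph{Ann. Probab.} 39 (2011).

\bibitem{JKO} V.~V. Jikov, S.~M. Kozlov and O.~A. Oleinik. \emph{Homogenization of differential operators and integral functionals}. Springer, 1994.

\bibitem{KM} T.~Kuusi and G.~Mingione. Linear potentials in nonlinear potential theory. \emph{Arch. Ration. Mech. Anal.} 207 (2013).

\bibitem{Lau} A.~Lau. Coarse-graining and quantitative stochastic homogenization of parabolic equations in high contrast. arXiv:2604.07528.

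\bibitem{T} M.~Talagrand. Concentration of measure and isoperimetric inequalities in product spaces. \emph{Publ. Math. Inst. Hautes \'Etudes Sci.} 81 (1995).

\bibitem{W} K.-O. Widman. H\"older continuity of solutions of elliptic systems. \emph{Manuscripta Math.} 5 (1971).

\bibitem{Y} V.~V. Yurinskii. Averaging of symmetric diffusion in a random medium. \emph{Sibirsk. Mat. Zh.} 27 (1986).

\end{thebibliography}

\end{document}
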